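\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Hh}{\mathcal H}
\newcommand{\BB}{\mathbf B}
\newcommand{\AAA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\SU}{\mathrm{SU}(1,1)}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

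\title[Beckner's constant for the nonlinear Fourier transform]{Beckner's constant in the nonlinear Hausdorff--Young inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a_f$ be the transmission coefficient of the Dirac system with potential $f$. We prove
\[
 \big\|(\log|a_f|^2)^{1/2}\big\|_{L^{p'}(\R)}
 \le p^{1/(2p)}(p')^{-1/(2p')}\,\|f\|_{L^p(\R)}
\]
for all $f\in L^p(\R)$, whenever $p'\ge4$ is an even integer and whenever $p'$ exceeds an absolute constant. The constant is that of Babenko and Beckner, and it is optimal. For these exponents this confirms a conjecture of Kova\v c, Oliveira e Silva and Rup\v ci\'c. For every other $1<p<2$ we replace Suragan's constant $1$ by an explicit smaller constant, which exceeds the optimal one by less than half a percent. We also prove a nonlinear form of the sharp Young inequality.
\end{abstract}

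\maketitle

\section{Introduction and main results}

\subsection{About the problem}
Given a complex-valued potential $f\in L^1(\R)$ and $\xi\in\R$, consider the Dirac system
\begin{equation}\label{eq:dirac}
 \partial_x\binom ab=
 \begin{pmatrix}
  0&\overline{f(x)}\e^{2\pi ix\xi}\\
  f(x)\e^{-2\pi ix\xi}&0
 \end{pmatrix}\binom ab,
 \qquad \binom ab(-\infty,\xi)=\binom10 .
\end{equation}
The limits $a_f(\xi)$, $b_f(\xi)$ of the solution at $x=+\infty$ form the $\SU$ nonlinear Fourier transform of $f$; see \cite{TT} for background. They satisfy $|a_f|^2-|b_f|^2=1$. The function
\[
 H_f(\xi):=\bigl(\log|a_f(\xi)|^2\bigr)^{1/2}
\]
is the nonlinear counterpart of $|\widehat f(\xi)|$, where $\widehat f(\xi)=\int f(x)\e^{-2\pi ix\xi}\dd x$. We write $\norm{\cdot}_p$ for the norm of $L^p(\R)$ and $p'$ for the conjugate exponent.

For $1<p\le2$ the sharp form of the linear Hausdorff--Young inequality is
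\begin{equation}\label{eq:beckner}
 \|\widehat f\|_{p'}\le\BB_p\norm f_p,
 \qquad \BB_p:=p^{1/(2p)}(p')^{-1/(2p')}.
\end{equation}
It is due to Babenko \cite{Babenko} for even integers $p'$ and to Beckner \cite{Beckner} in general. Let $C_p$ be the least constant such that
\begin{equation}\label{eq:NHY}
 \norm{H_f}_{p'}\le C_p\norm f_p,\qquad f\in L^1(\R)\cap L^p(\R).
\end{equation}
The work of Christ and Kiselev \cite{CK1,CK2} shows that $C_p<\infty$ for $1<p<2$. Muscalu, Tao and Thiele \cite{MTT} asked whether $C_p$ stays bounded as $p\uparrow2$, and Kova\v c \cite{Kovac} proved this in a Cantor group model. Suragan \cite{Suragan} recently answered the question by proving $C_p\le1$. He deduced this from a discrete inequality proposed in \cite{KOR22}, for which the constant $1$ is optimal. Sharp inequalities for products indexed by binary cubes have since been obtained by Crmari\'c and Rup\v ci\'c \cite{CR}.

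On the real line, Gaussian potentials of small amplitude give only $C_p\ge\BB_p$. Kova\v c, Oliveira e Silva and Rup\v ci\'c \cite[Section~1]{KOR19} put forward the conjecture that
\begin{equation}\label{eq:conj}
 C_p=\BB_p,\qquad 1<p<2.
\end{equation}
They proved the corresponding inequality for potentials which are small in $L^1$ and satisfy two further concentration hypotheses. The determination of $C_p$ is also left open in \cite{Suragan}. To our knowledge, nothing beyond $\BB_p\le C_p\le1$ was known for any $1<p<2$.

\subsection{Main results}
Our main theorem proves \eqref{eq:conj} for Babenko's exponents and on a whole interval of exponents adjacent to $p=1$. There is no restriction on the size or the shape of the potential.

\begin{theorem}\label{thm:main}
There is an absolute constant $q_0<\infty$ with the following property. Let $1<p<2$ and suppose that
\begin{enumerate}
\item[(a)] $p'$ is an even integer, or
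\item[(b)] $p'\ge q_0$.
\end{enumerate}
Then every $f\in L^1(\R)\cap L^p(\R)$ satisfies
\begin{equation}\label{eq:main}
 \big\|(\log|a_f|^2)^{1/2}\big\|_{p'}\le\BB_p\norm f_p ,
\end{equation}
and the constant cannot be lowered.
\end{theorem}

Case (a) is the diagonal case of the next theorem. Its linearization, combined with Plancherel's theorem, is the sharp Young inequality of Beckner \cite{Beckner} and Brascamp--Lieb \cite{BL} for $\norm{f_1*\cdots*f_n}_2$.

\begin{theorem}\label{thm:young}
Let $1<p_1,\ldots,p_n\le2$ satisfy $\sum_j1/p_j'=1/2$, and let $f_j\in L^1(\R)\cap L^{p_j}(\R)$. Then
\begin{equation}\label{eq:young}
 \norm{H_{f_1}\cdots H_{f_n}}_2\le\prod_{j=1}^n\BB_{p_j}\norm{f_j}_{p_j}.
\end{equation}
The constant is optimal for every choice of the exponents.
\end{theorem}

We do not prove \eqref{eq:conj} for the remaining exponents, but we come close to it. Given $1<p<2$, choose an integer $k\ge1$ and $\vartheta\in[0,1]$ with $\frac1{p'}=\frac{1-\vartheta}{2k}+\frac{\vartheta}{2k+2}$, and put
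\begin{equation}\label{eq:Ap}
 \AAA_p:=\BB_{(2k)'}^{\,1-\vartheta}\,\BB_{(2k+2)'}^{\,\vartheta}.
\end{equation}

\begin{theorem}\label{thm:all}
For every $1<p<2$,
\[
 \BB_p\le C_p\le\AAA_p<\min\{1,\ 1.005\,\BB_p\}.
\]
\end{theorem}

For $f\in L^p(\R)$ with $1<p<2$, the limit
\begin{equation}\label{eq:CK}
 a_f(\xi):=\lim_{R\to\infty}a_{f\one_{[-R,R]}}(\xi)
\end{equation}
exists for almost every $\xi$ by \cite{CK1,CK2}. With this definition the integrability hypothesis can be dropped.

\begin{corollary}\label{cor:Lp}
Let $1<p<2$ and $f\in L^p(\R)$. Then $\norm{H_f}_{p'}\le\AAA_p\norm f_p$. In cases \textup{(a)} and \textup{(b)} of Theorem \ref{thm:main}, $\norm{H_f}_{p'}\le\BB_p\norm f_p$.
\end{corollary}

\subsection{About the proof}
We start from two ideas of Suragan \cite{Suragan}: to realize $H_f$ as a Hilbert norm through the kernel of the Dirichlet space, and to freeze the nonlinear background. In the continuous setting they give
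\[
 H_f=|T_ff|,\qquad T_fv(\xi)=\int_\R v(x)E_f(x,\xi)\dd x,
\]
where the $E_f(x,\xi)$ are unit vectors. The $L^1$ and $L^2$ bounds for $T_f$ lead to the constant $1$. To go below it, we use that the inner products of these vectors extend holomorphically to the upper half-plane, with exponential decay. Unlike orthogonality, this property passes to tensor products, provided that all the points $x_1,\ldots,x_n$ move in the same direction. It gives an $L^2$ estimate along every increasing curve in $\R^n$.

We then foliate $\R^n$ by increasing curves adapted to the data, using the monotone maps which transport Gaussian densities to $|f_j|^{p_j}$. The combination of these maps with the arithmetic--geometric mean inequality is borrowed from Barthe's proof of the sharp Young inequality \cite{Barthe}. This proves Theorem \ref{thm:young}, and Theorem \ref{thm:all} follows by interpolation.

Case (b) of Theorem \ref{thm:main} needs a different argument. We show that, for large $p'$, a minimal counterexample is small in $L^1$ and almost attains equality in $H_f\le\norm f_1$ on the frequencies that matter. At those frequencies the first nonlinear correction is negative, and \eqref{eq:beckner} gives a contradiction. The favourable sign of this correction near Gaussians was discovered in \cite{KOR19}.

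\medskip

Section \ref{sec:prelim} introduces $T_f$ and proves the $L^2$ estimate. Section \ref{sec:young} proves Theorems \ref{thm:young} and \ref{thm:all}, together with Theorem \ref{thm:main}(a). Section \ref{sec:large} proves Theorem \ref{thm:main}(b) and Corollary \ref{cor:Lp}.

\section{Preliminaries}\label{sec:prelim}

For an interval $I$, possibly unbounded, we write $f_I:=f\one_I$. Norms of vectors in Hilbert spaces are denoted by $|\cdot|$, and inner products are linear in the first variable.

\subsection{The transmission coefficient}
The following facts are classical (cf.\ \cite{MTT,TT}).

\begin{lemma}\label{lem:analytic}
Let $f\in L^1(\R)$. Then $a_f=\exp L_f$ on $\R$, where $L_f$ is bounded and continuous on $\{\Ima\zeta\ge0\}$, holomorphic in its interior, and
\[
 \Rea L_f\ge0,\qquad \lim_{\eta\to+\infty}L_f(i\eta)=0.
\]
Moreover, for each $\xi\in\R$ the map $f\mapsto a_f(\xi)$ is continuous on $L^1(\R)$.
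\end{lemma}

\begin{proof}
In terms of $c=\e^{2\pi ix\zeta}b$, the system \eqref{eq:dirac} with spectral parameter $\zeta$ reads
\[
 a(x,\zeta)=1+\int_{-\infty}^x\overline{f(y)}c(y,\zeta)\dd y,
 \qquad
 c(x,\zeta)=\int_{-\infty}^x\e^{2\pi i(x-y)\zeta}f(y)a(y,\zeta)\dd y .
\]
For $\Ima\zeta\ge0$ the $m$th term of the Volterra series is bounded by $\norm f_1^m/m!$. Hence $a$ and $c$ are bounded by $\e^{\norm f_1}$, continuous in $\zeta$ and in $f$, and holomorphic for $\Ima\zeta>0$. Since
\[
 \partial_x\bigl(|a|^2-|c|^2\bigr)=4\pi(\Ima\zeta)|c|^2\ge0,
\]
we have $|a|^2\ge1+|c|^2$. Therefore $L_f:=\int\overline f\,(c/a)\dd x$ is a logarithm of $a(+\infty,\cdot)$, with $|L_f|\le\norm f_1$ and $\Rea L_f\ge0$. By dominated convergence $c(x,i\eta)\to0$ for each $x$, and then $L_f(i\eta)\to0$.
\end{proof}

For real $\xi$, the fundamental matrix of \eqref{eq:dirac} is
\[
 M(x)=\begin{pmatrix}a(x)&\overline{b(x)}\\ b(x)&\overline{a(x)}\end{pmatrix},
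 \qquad \det M(x)=1,
\]
where we suppress $\xi$. For $y\le x$, the terminal matrix of the potential $f_{[y,x]}$ is $M(x)M(y)^{-1}$. In particular,
\begin{equation}\label{eq:transfer}
 a_{f_{[y,x]}}=a(x)\overline{a(y)}-\overline{b(x)}b(y).
\end{equation}

\subsection{The frozen operator}
Let $\Hh=\ell^2(\N)$. As in \cite{Suragan}, put $\Phi(z)=(z^m/\sqrt m)_{m\ge1}$ for $|z|<1$. Then
\[
 |\Phi(z)|^2=-\log(1-|z|^2),\qquad
 \ip{\Phi'(z)}{\Phi'(w)}=(1-z\overline w)^{-2}.
\]
For $f,v\in L^1(\R)$ let $\rho=b/\overline a$, where $(a,b)$ solves \eqref{eq:dirac}, and define
\[
 E_f(x,\xi):=\frac{\e^{-2\pi ix\xi}}{\overline{a(x,\xi)}^{\,2}}\,\Phi'\bigl(\rho(x,\xi)\bigr),
 \qquad
 T_fv(\xi):=\int_\R v(x)E_f(x,\xi)\dd x .
\]
The function $E_f:\R^2\to\Hh$ is continuous.

\begin{lemma}\label{lem:gram}
For $y\le x$,
\begin{equation}\label{eq:gram}
 \ip{E_f(y,\xi)}{E_f(x,\xi)}=\e^{2\pi i(x-y)\xi}\,a_{f_{[y,x]}}(\xi)^{-2}.
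\end{equation}
In particular $|E_f|=1$ and
\begin{equation}\label{eq:square}
 |T_fv(\xi)|^2=2\Rea\iint_{y<x}v(y)\overline{v(x)}\,\e^{2\pi i(x-y)\xi}\,a_{f_{[y,x]}}(\xi)^{-2}\dd y\dd x .
\end{equation}
For every interval $I$, including $I=\R$,
\begin{equation}\label{eq:HT}
 H_{f_I}=|T_ff_I|.
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:gram} equals
\[
 \e^{2\pi i(x-y)\xi}\Bigl(a(x)\overline{a(y)}\,\bigl(1-\rho(y)\overline{\rho(x)}\bigr)\Bigr)^{-2},
\]
so \eqref{eq:gram} follows from \eqref{eq:transfer}. Expanding the square gives \eqref{eq:square}.

By \eqref{eq:dirac} and $|a|^2-|b|^2=1$, we have $\partial_x\rho=f\e^{-2\pi ix\xi}/\overline a^{\,2}$. Since $\rho$ stays in a compact subset of the unit disk, $\Phi(\rho)$ is absolutely continuous in $x$, with derivative $fE_f$. Thus $T_ff=\Phi(b_f/\overline{a_f})$, and $|T_ff|^2=\log|a_f|^2$. Finally, \eqref{eq:square} shows that $|T_ff_I|=|T_{f_I}f_I|$.
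\end{proof}

\subsection{A Bessel inequality}
The next lemma is our substitute for Plancherel's theorem.

\begin{lemma}\label{lem:bessel}
Let $e(t,\xi)$ be a continuous family of unit vectors in a Hilbert space, and let $S\in C^1(\R)$ satisfy $S'>0$. Suppose that for all $s<t$ the function $\xi\mapsto\ip{e(s,\xi)}{e(t,\xi)}$ has an extension $K_{s,t}$ which is continuous on $\{\Ima\zeta\ge0\}$, holomorphic in its interior, and satisfies
\[
 |K_{s,t}(\zeta)|\le\e^{-2\pi(S(t)-S(s))\Ima\zeta}.
\]
Then, for $v\in L^1(\R)$,
\[
 \int_\R\Bigl|\int_\R v(t)e(t,\xi)\dd t\Bigr|^2\dd\xi\le\int_\R\frac{|v(t)|^2}{S'(t)}\dd t .
\]
\end{lemma}

\begin{proof}
Let $\eta>0$. The Poisson formula gives $\int K_{s,t}(\xi)\frac{\eta^2}{\xi^2+\eta^2}\dd\xi=\pi\eta K_{s,t}(i\eta)$. By Fubini's theorem,
\[
 \int_\R\Bigl|\int_\R v(t)e(t,\xi)\dd t\Bigr|^2\frac{\eta^2\dd\xi}{\xi^2+\eta^2}
 \le\pi\eta\iint_{\R^2}|v(s)||v(t)|\,\e^{-2\pi\eta|S(t)-S(s)|}\dd s\dd t .
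\]
We have
\[
 2|v(s)||v(t)|\le|v(s)|^2\frac{S'(t)}{S'(s)}+|v(t)|^2\frac{S'(s)}{S'(t)},
 \qquad
 \pi\eta\int_\R\e^{-2\pi\eta|S(t)-S(s)|}S'(t)\dd t\le1 .
\]
So the right-hand side is at most $\int|v|^2/S'$. Let $\eta\to\infty$ and use monotone convergence.
\end{proof}

By Lemma \ref{lem:analytic} and \eqref{eq:gram}, the family $E_f$ satisfies these hypotheses with $S(t)=t$. Hence $\norm{T_fv}_2\le\norm v_2$, while $\norm{T_fv}_\infty\le\norm v_1$ is trivial. The Riesz--Thorin theorem holds for $\Hh$-valued functions with the usual constant and the usual proof. We obtain
\begin{equation}\label{eq:one}
 \norm{T_fv}_{p'}\le\norm v_p,\qquad 1\le p\le2,\quad f\in L^1(\R),\quad v\in L^1(\R)\cap L^p(\R).
\end{equation}
The case $v=f$ is Suragan's inequality $C_p\le1$.

\section{Proofs of Theorems \ref{thm:young} and \ref{thm:all}}\label{sec:young}

\subsection{Transport to Gaussians}
We prove a stronger statement, in which the backgrounds are independent of the inputs.

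\begin{proposition}\label{prop:young}
Let $p_1,\ldots,p_n$ be as in Theorem \ref{thm:young}. For all $f_j\in L^1(\R)$ and $v_j\in L^1(\R)\cap L^{p_j}(\R)$,
\[
 \Bigl\|\prod_{j=1}^n|T_{f_j}v_j|\Bigr\|_2\le\prod_{j=1}^n\BB_{p_j}\norm{v_j}_{p_j}.
\]
\end{proposition}

\begin{proof}
The case $n=1$ is contained in \eqref{eq:one}, so let $n\ge2$. Put $q_j=p_j'$ and $\theta_j=2/q_j$, so that $\sum_j\theta_j=1$.

Functions whose modulus is continuous and strictly positive are dense in $L^1\cap L^{p_j}$, and $L^1$ convergence of $v_j$ implies uniform convergence of $T_{f_j}v_j$. By Fatou's lemma and homogeneity, we may therefore assume that $|v_j|$ is continuous and strictly positive, with $\norm{v_j}_{p_j}=1$. Define $X_j:\R\to\R$ by
\[
 \int_{-\infty}^{X_j(y)}|v_j(x)|^{p_j}\dd x=\int_{-\infty}^y(p_j\theta_j)^{1/2}\e^{-\pi p_j\theta_js^2}\dd s .
\]
Then $X_j$ is a $C^1$ diffeomorphism of $\R$ with $X_j'>0$. Differentiating this relation, we see that $u_j:=(v_j\circ X_j)X_j'\in L^1(\R)$ satisfies
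\begin{equation}\label{eq:uj}
 |u_j(y)|=c_j\,\e^{-\pi\theta_jy^2}X_j'(y)^{\theta_j/2},\qquad c_j:=(p_j\theta_j)^{1/(2p_j)}.
\end{equation}
The product $\prod_j|T_{f_j}v_j(\xi)|$ is the norm in $\Hh^{\otimes n}$ of
\[
 \Psi(\xi):=\bigotimes_{j=1}^nT_{f_j}v_j(\xi)
 =\int_{\R^n}\prod_{j=1}^nu_j(y_j)\ \bigotimes_{j=1}^nE_{f_j}\bigl(X_j(y_j),\xi\bigr)\dd y .
\]

Write $y_j=r_j+t$, where $t\in\R$ and $r$ lies in the hyperplane $\Pi=\{r:\sum_j\theta_jr_j=0\}$. Normalize Lebesgue measure on $\Pi$ so that $\mathrm dy=\mathrm dr\dd t$. With $Q(r)=\sum_j\theta_jr_j^2$ we have $\sum_j\theta_jy_j^2=Q(r)+t^2$. Integrating $\exp(-\pi\sum_j\theta_jy_j^2)$ in both systems of coordinates gives
\begin{equation}\label{eq:gauss}
 \int_\Pi\e^{-\pi Q(r)}\dd r=\prod_j\theta_j^{-1/2}.
\end{equation}
By Fubini's theorem $\Psi=\int_\Pi\Psi_r\dd r$, where for almost every $r$
\[
 \Psi_r(\xi):=\int_\R\prod_ju_j(r_j+t)\ e_r(t,\xi)\dd t,
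 \qquad
 e_r(t,\xi):=\bigotimes_jE_{f_j}\bigl(X_j(r_j+t),\xi\bigr),
\]
and the scalar factor is integrable in $t$.

Fix such an $r$ and let $s<t$. Every $X_j$ is increasing, so $\ip{e_r(s,\xi)}{e_r(t,\xi)}$ is a product of $n$ factors of the form \eqref{eq:gram}, each with its two points in the correct order. By Lemma \ref{lem:analytic}, the family $e_r$ satisfies the hypotheses of Lemma \ref{lem:bessel} with
\[
 S(t)=\sum_jX_j(r_j+t).
\]
Together with \eqref{eq:uj}, this yields
\[
 \norm{\Psi_r}_2^2\le\e^{-2\pi Q(r)}\Bigl(\prod_jc_j^2\Bigr)\int_\R\e^{-2\pi t^2}\,
 \frac{\prod_jX_j'(r_j+t)^{\theta_j}}{\sum_jX_j'(r_j+t)}\dd t .
\]
The arithmetic--geometric mean inequality gives $\prod_j(X_j'/\theta_j)^{\theta_j}\le\sum_jX_j'$. Hence
\[
 \norm{\Psi_r}_2\le2^{-1/4}\e^{-\pi Q(r)}\prod_jc_j\theta_j^{1/q_j}.
\]
Minkowski's inequality and \eqref{eq:gauss} now give
\begin{equation}\label{eq:constant}
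 \norm\Psi_2\le2^{-1/4}\prod_jc_j\theta_j^{1/q_j-1/2}
 =2^{-1/4}\prod_jp_j^{1/(2p_j)}\theta_j^{1/(2q_j)}
 =\prod_j\BB_{p_j}.
\end{equation}
In the last step we used $\theta_j=2/q_j$ and $\sum_j1/(2q_j)=1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:young}]
Inequality \eqref{eq:young} is Proposition \ref{prop:young} with $v_j=f_j$, by \eqref{eq:HT}. For optimality, \eqref{eq:square} and Lemma \ref{lem:analytic} show that
\begin{equation}\label{eq:linearize}
 \varepsilon^{-1}H_{\varepsilon g}(\xi)=|T_{\varepsilon g}\,g(\xi)|\longrightarrow|\widehat g(\xi)|,\qquad\varepsilon\downarrow0,
\end{equation}
for all $g\in L^1(\R)$ and $\xi\in\R$. Take $g_j(x)=\e^{-\pi x^2/\theta_j}$. Then
\[
 \Bigl\|\prod_j\widehat g_j\Bigr\|_2=2^{-1/4}\prod_j\theta_j^{1/2},
 \qquad
 \norm{g_j}_{p_j}=(\theta_j/p_j)^{1/(2p_j)}.
\]
The resulting quotient is the constant in \eqref{eq:constant}. Fatou's lemma completes the proof.
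\end{proof}

\subsection{Even exponents and interpolation}
Since Gaussians give equality in \eqref{eq:beckner}, formula \eqref{eq:linearize} and Fatou's lemma show that
\begin{equation}\label{eq:lower}
 C_p\ge\BB_p,\qquad1<p<2.
\end{equation}
If $p'=2k$, apply Proposition \ref{prop:young} with $n=k$ equal factors. This gives
\begin{equation}\label{eq:even}
 \norm{T_fv}_{2k}\le\BB_{(2k)'}\norm v_{(2k)'},\qquad k=1,2,\ldots
\end{equation}
Taking $v=f$ proves Theorem \ref{thm:main}(a).

\begin{proof}[Proof of Theorem \ref{thm:all}]
For fixed $f$ the operator $T_f$ is linear. Interpolating between two consecutive cases of \eqref{eq:even} gives $\norm{T_fv}_{p'}\le\AAA_p\norm v_p$. Thus $C_p\le\AAA_p$. Since $\BB_p<1$ for $1<p<2$, we also have $\AAA_p<1$.

It remains to compare $\AAA_p$ with $\BB_p$. We have $\log\BB_p=\ell(1/p')$, where
\[
 \ell(s)=\tfrac12\bigl(s\log s-(1-s)\log(1-s)\bigr),
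 \qquad
 \ell'(s)=1+\tfrac12\log\bigl(s(1-s)\bigr),
\]
and $0\le\ell''(s)\le1/(2s)$ on $(0,1/2]$. The number $\log(\AAA_p/\BB_p)$ is the difference between a chord of $\ell$ over $[\frac1{2k+2},\frac1{2k}]$ and $\ell$ itself. For $k\ge2$ it is at most
\[
 \frac{k+1}8\Bigl(\frac1{2k(k+1)}\Bigr)^2\le\frac1{384}.
\]
For $k=1$ the chord has slope $\frac12\log\frac{27}{16}$. The difference is therefore largest when $s(1-s)=\frac{27}{16}\e^{-2}$, that is, at $s=0.35295\ldots$, where it equals $0.00447\ldots$ Both bounds are smaller than $\log1.005=0.00498\ldots$
\end{proof}

\section{Proof of Theorem \ref{thm:main} for large exponents}\label{sec:large}

\subsection{Two perturbation lemmas}
The first lemma compares $H_f$ with $|\widehat f|$. The expansion of the Riccati equation in its proof follows \cite{KOR19}.

\begin{lemma}\label{lem:small}
Let $1<p<2$, $f\in L^1(\R)\cap L^p(\R)$ and $\delta=\norm f_1$.
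\begin{enumerate}
\item[(i)] We have $H_f\le|\widehat f|+R$, where $R\ge0$ and $\norm R_{p'}\le2\delta^2\norm f_p$.
\item[(ii)] There is an absolute constant $\varepsilon_0\in(0,1)$ such that, if $\delta\le\varepsilon_0$ and $H_f(\xi)\ge(1-\varepsilon_0)\delta$, then
\[
 |\widehat f(\xi)|\ge H_f(\xi)+\delta^3/13 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:dirac}, the quotient $r=b/a$ satisfies
\begin{equation}\label{eq:riccati}
 r(x,\xi)=\int_{-\infty}^xf(y)\e^{-2\pi iy\xi}\dd y-\int_{-\infty}^x\overline{f(y)}\e^{2\pi iy\xi}\,r(y,\xi)^2\dd y .
\end{equation}
Write $H^x=H_{f_{(-\infty,x]}}$. Then $H^x\le\delta$ by \eqref{eq:HT}, and $|r(x,\cdot)|^2=1-\exp(-(H^x)^2)$. It follows that
\[
 \bigl(1-\tfrac12\delta^2\bigr)H^x\le|r(x,\cdot)|\le H^x\le\delta .
\]
Hence $H_f\le|\widehat f|+R$ with
\[
 R=\tfrac12\delta^2H_f+\delta\int_\R|f(y)|\,H^y\dd y .
\]
Minkowski's inequality and \eqref{eq:one} prove (i). Note also that $R\le2\delta^3$.

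For (ii), let $\varepsilon$ be small, $\delta\le\varepsilon$ and $H_f(\xi)\ge(1-\varepsilon)\delta$. After modulating $f$ and multiplying it by a unimodular constant, we may assume that $\xi=0$ and $\widehat f(0)\ge0$. Then $\widehat f(0)\ge H_f(0)-2\delta^3\ge(1-3\varepsilon)\delta$. Since $\bigl|f-|f|\bigr|^2=2|f|(|f|-\Rea f)$, the Cauchy--Schwarz inequality gives
\[
 \int_\R\bigl|f-|f|\bigr|\dd x\le\bigl(2\delta(\delta-\widehat f(0))\bigr)^{1/2}\le\sqrt{6\varepsilon}\,\delta .
\]
Let $P(x)=\int_{-\infty}^x|f|$. By \eqref{eq:riccati}, $r(x,0)=P(x)+O(\sqrt\varepsilon\,\delta)$. Inserting this into \eqref{eq:riccati}, we get
\[
 r(+\infty,0)=\widehat f(0)-\int_\R P'P^2\dd x+O(\sqrt\varepsilon\,\delta^3)
 =\widehat f(0)-\frac{\delta^3}3+O(\sqrt\varepsilon\,\delta^3).
\]
The modulus of $r(+\infty,0)$ has the same expansion, and it equals $\delta(1+O(\varepsilon))$. Since $(-\log(1-s^2))^{1/2}=s+s^3/4+O(s^5)$, we conclude that
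\[
 H_f(0)=\widehat f(0)-\frac{\delta^3}{12}+O(\sqrt\varepsilon\,\delta^3).
\]
All implied constants are absolute, so (ii) follows.
\end{proof}

The second lemma controls a change of background. It is important that $h$ may be large in $L^1$.

\begin{lemma}\label{lem:background}
Let $f=g+h$, where $g,h\in L^1(\R)\cap L^2(\R)$ and $\norm g_1\le1/2$. Then, for $v\in L^1(\R)$,
\[
 \bigl\||T_fv|^2-|T_gv|^2\bigr\|_2\le3\norm v_1^2\bigl(\norm h_2+\norm h_{4/3}^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Delta=\sup_I\|H_{f_I}^2-H_{g_I}^2\|_2$, the supremum being over all intervals. It is finite by \eqref{eq:HT} and \eqref{eq:one} with $p=4/3$.

By Lemma \ref{lem:analytic}, $L_{f_I}-L_{g_I}$ is a bounded holomorphic function which vanishes at $i\infty$. Its real part on $\R$ is $\frac12(H_{f_I}^2-H_{g_I}^2)\in L^2(\R)$. Its imaginary part is therefore the Hilbert transform of its real part, and $\norm{L_{f_I}-L_{g_I}}_2\le\Delta/\sqrt2$. The function $\e^{-2z}$ is $2$-Lipschitz on $\{\Rea z\ge0\}$, so $\|a_{f_I}^{-2}-a_{g_I}^{-2}\|_2\le\sqrt2\,\Delta$. By \eqref{eq:square} and Minkowski's inequality,
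\begin{equation}\label{eq:Delta}
 \bigl\||T_fv|^2-|T_gv|^2\bigr\|_2\le\sqrt2\,\Delta\norm v_1^2 .
\end{equation}
On the other hand, \eqref{eq:HT} gives
\[
 H_{f_I}^2-H_{g_I}^2=\bigl(|T_fg_I|^2-|T_gg_I|^2\bigr)+2\Rea\ip{T_fg_I}{T_fh_I}+|T_fh_I|^2 .
\]
We estimate the first term by \eqref{eq:Delta} and the other two by \eqref{eq:one}. This gives
\[
 \Delta\le\tfrac{\sqrt2}4\Delta+\norm h_2+\norm h_{4/3}^2 .
\]
Since $\sqrt2/(1-\sqrt2/4)<3$, the lemma follows from \eqref{eq:Delta}.
\end{proof}

\subsection{A minimal counterexample}
Write $q=p'$. Suppose that \eqref{eq:main} fails for a sequence of exponents $q\to\infty$. All limits below are taken along this sequence, and the dependence on $q$ is suppressed.

By density, Lemma \ref{lem:analytic} and Fatou's lemma, for each of these $q$ there is a counterexample which is a compactly supported simple function. Among such counterexamples, choose $f$ so that $|f|$ takes the least possible number of nonzero values. Put
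\[
 d=\norm f_p,\qquad F=f/d,\qquad T=T_f,\qquad U=|TF|=H_f/d,\qquad\Lambda=\norm U_q .
\]
Then $\BB_p<\Lambda\le1$. Since
\begin{equation}\label{eq:Bq}
 \BB_p^{\,q}\ge q^{-1/2},
\end{equation}
we have $\Lambda\to1$. Define functions $\tau,\sigma$ and probability measures $\nu,\mu$ by
\[
 \tau=|F|^{p-1},\qquad\mathrm d\nu=|F|^p\dd x,\qquad
 \sigma=U/\Lambda,\qquad\mathrm d\mu=\sigma^q\dd\xi .
\]
For a measurable set $J$,
\begin{equation}\label{eq:moments}
 \int_J|F|=\int_J\tau^{-1}\dd\nu,\qquad
 \int_J|F|^2=\int_J\tau^{q-2}\dd\nu,\qquad
 \int_J|F|^{4/3}=\int_J\tau^{(q-4)/3}\dd\nu .
\end{equation}
Replacing $f$ by $\lambda f(\lambda\,\cdot)$ replaces $H_f$ by $H_f(\cdot/\lambda)$. This preserves $\Lambda$ and the minimality of $f$, and it multiplies the values of $\tau$ by $\lambda^{1/q}$. We may thus assume that
\begin{equation}\label{eq:median}
 \nu(\tau\le1)\ge\tfrac12,\qquad\nu(\tau\ge1)\ge\tfrac12 .
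\end{equation}

\begin{lemma}\label{lem:concentration}
We have $\tau\to1$ in $\nu$-probability and $\sigma\to1$ in $\mu$-probability.
\end{lemma}

\begin{proof}
Let $G=\Lambda^{-1}\sigma^{q-2}\,TF$. Then $\Lambda=\int\ip{TF}{G}\dd\xi$, and
\[
 \int_J|G|=\int_J\sigma^{-1}\dd\mu,\qquad\int_J|G|^2=\int_J\sigma^{q-2}\dd\mu .
\]
Fix $\theta\in(0,1)$. For $i,j\in\mathbb Z$ put
\[
 J_i=\{\theta^{i+1}<\tau\le\theta^i\},\qquad
 J_j'=\{\theta^{j+1}<\sigma\le\theta^j\},\qquad
 \Lambda_{ij}=\int_{J_j'}\ip{T(F\one_{J_i})}{G}\dd\xi ,
\]
so that $\Lambda=\sum_{i,j}\Lambda_{ij}$. The cases $p=1$ and $p=2$ of \eqref{eq:one}, together with \eqref{eq:moments}, give
\[
 |\Lambda_{ij}|\le\theta^{-(i+j+2)}\nu(J_i)\mu(J_j'),
 \qquad
 |\Lambda_{ij}|\le\theta^{(i+j)(q-2)/2}\bigl(\nu(J_i)\mu(J_j')\bigr)^{1/2}.
\]
By the second bound and the Cauchy--Schwarz inequality, the terms with $i+j\ge1$ contribute at most $\sum_{l\ge1}\theta^{l(q-2)/2}=o(1)$. If $i+j\le0$, then on $J_i\times J_j'$ we have $\tau\sigma>\theta^2$ and $\theta^{-(i+j)}\le\min\{1,(\tau\sigma)^{-1}\}$. The first bound therefore gives
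\[
 \Lambda\le o(1)+\theta^{-2}\iint_{\{\tau\sigma>\theta^2\}}\min\{1,(\tau\sigma)^{-1}\}\dd\nu\dd\mu .
\]
If $0<\varepsilon<1$ and $\theta^2>1-\varepsilon$, the double integral is at most
\[
 1-\frac{\varepsilon}{1+\varepsilon}\,(\nu\otimes\mu)\bigl(|\tau\sigma-1|>\varepsilon\bigr).
\]
Let $q\to\infty$ and then $\theta\uparrow1$. Since $\Lambda\to1$, we find that $\tau\sigma\to1$ in $\nu\otimes\mu$-probability. By \eqref{eq:median},
\[
 \mu(|\sigma-1|>\varepsilon)\le2\,(\nu\otimes\mu)\bigl(|\tau\sigma-1|>\varepsilon\bigr)\longrightarrow0 .
\]
The assertion about $\tau=(\tau\sigma)/\sigma$ follows.
\end{proof}

Concentration of $\tau$ does not yet bound $\norm F_1$, because $F$ could have a long and low tail. We split off this tail. Let $t$ be the largest number in $[0,1/2]$ such that $\nu(\tau\le t)\ge t^2$; it exists because $\nu(\tau\le t)$ is nondecreasing in $t$. Put
\[
 F_1=F\one_{\{\tau\le t\}},\qquad F_0=F-F_1,\qquad m=\nu(\tau\le t)=\norm{F_1}_p^p .
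\]
Then $t^2\le m$, and $m\to0$ by Lemma \ref{lem:concentration}. By \eqref{eq:moments},
\begin{equation}\label{eq:F0}
 \norm{F_0}_1=\int_0^\infty\nu(t<\tau\le s)\,\frac{\mathrm ds}{s^2}\longrightarrow1 .
\end{equation}
Indeed, the integrand is at most $1$ for $s\le1/2$ by the maximality of $t$. It is always at most $s^{-2}$, and it tends to $s^{-2}\one_{\{s>1\}}$ for $s\ne1$. For $q\ge8$, \eqref{eq:moments} also gives
\begin{equation}\label{eq:F1}
 \norm{F_1}_2+\norm{F_1}_{4/3}^2\le2t^{(q-4)/2}\le32\cdot2^{-q/2}\,m .
\end{equation}

\begin{lemma}\label{lem:d}
We have $d\to0$.
\end{lemma}

\begin{proof}
Split $\R$ into half-lines $I_-$ and $I_+$, each carrying half of $\norm{F_0}_1$. Fix $0<\varepsilon<1$. By Lemma \ref{lem:concentration}, for large $q$ the set $\{|\sigma-1|\le\varepsilon\}$ has Lebesgue measure at least $\frac12(1+\varepsilon)^{-q}$. By \eqref{eq:one}, \eqref{eq:F1} and Chebyshev's inequality, the sets $\{|T(F_1\one_{I_\pm})|>\varepsilon\}$ have measure $O(\varepsilon^{-2}2^{-q})$, which is much smaller. Letting $\varepsilon$ tend to zero slowly, we obtain $\varepsilon_q\to0$ and points $\xi_q$ with
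\[
 \sigma(\xi_q)\ge1-\varepsilon_q,\qquad|T(F_1\one_{I_\pm})(\xi_q)|\le\varepsilon_q .
\]
Put $A=d\,(\frac12\norm{F_0}_1+\varepsilon_q)$. By \eqref{eq:HT} and \eqref{eq:F0},
\[
 H_{f_{I_\pm}}(\xi_q)\le A,\qquad H_f(\xi_q)\ge(1-o(1))\,2A .
\]
The terminal matrix of $f$ is the product of those of $f_{I_+}$ and $f_{I_-}$. At $\xi_q$ this gives
\[
 |a_f|\le|a_{f_{I_+}}||a_{f_{I_-}}|+|b_{f_{I_+}}||b_{f_{I_-}}|\le2\e^{A^2}-1 .
\]
Consequently
\[
 \kappa(A):=\frac{\log(2\e^{A^2}-1)}{2A^2}\ge1-o(1).
\]
The function $\kappa$ is continuous on $(0,\infty)$ and tends to $1/2$ at infinity. It is strictly less than $1$, because $2\e^s-1<\e^{2s}$ for $s>0$. Hence $A\to0$, and so $d\to0$.
\end{proof}

\begin{lemma}\label{lem:notail}
For all large $q$ we have $F_1=0$.
\end{lemma}

\begin{proof}
Suppose that $m>0$, and let $g=dF_0$. Then $|g|$ takes fewer nonzero values than $|f|$, so $g$ satisfies \eqref{eq:main}. Put
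\[
 V=|T_gF_0|=H_g/d,\qquad W=|TF_0|,\qquad D=|TF_1| .
\]
Then $U\le W+D$, and
\begin{equation}\label{eq:V}
 \int V^q\le\BB_p^{\,q}(1-m)^{q-1}\le\BB_p^{\,q}(1-m).
\end{equation}
Take $q$ so large that $d\le1$, $\norm g_1\le1/2$, $\norm{F_0}_1\le1.05$ and $m\le1/44$. In particular $W\le1.05$. By \eqref{eq:one}, the functions $U^{q/2}$ and $W^{q/2}$ have $L^2$ norm at most $1$.

On $\{D>0.05\}$ we have $U\le22D$. By \eqref{eq:one},
\[
 \int_{\{D>0.05\}}U^q\le22^qm^{q-1}=O(2^{-q})\,m .
\]
On $\{D\le0.05\}$ we have $U\le1.1$, and so
\[
 U^q-W^q\le qU^{q-1}D\le q\,(1.1)^{q/2}\,U^{q/2}D .
\]
Similarly, on all of $\R$,
\[
 W^q-V^q\le\tfrac q2W^{q-2}|W^2-V^2|\le q\,(1.1)^{q/2}\,W^{q/2}|W^2-V^2| .
\]
Now $\norm D_2\le\norm{F_1}_2$. Lemma \ref{lem:background}, with $h=dF_1$ and $v=F_0$, and \eqref{eq:F1} therefore show that
\[
 \norm D_2+\norm{W^2-V^2}_2=O(2^{-q/2})\,m .
\]
Combining these estimates with the Cauchy--Schwarz inequality and \eqref{eq:V}, we obtain
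\[
 \Lambda^q=\int U^q\le\BB_p^{\,q}-m\Bigl(\BB_p^{\,q}-O\bigl(q\,(0.55)^{q/2}\bigr)\Bigr),
\]
with an absolute implied constant. By \eqref{eq:Bq}, this contradicts $\Lambda>\BB_p$ when $q$ is large.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:main}]
Let $\delta=\norm f_1$. Lemmas \ref{lem:d} and \ref{lem:notail} and \eqref{eq:F0} give $\delta/d\to1$ and $\delta\to0$. Since $H_f=d\Lambda\sigma$, Lemma \ref{lem:concentration} shows that the set
\[
 \Omega=\{\xi:H_f(\xi)\ge(1-\varepsilon_0)\delta\}
\]
satisfies $\mu(\Omega)\to1$. By the convexity of $s\mapsto s^q$,
\[
 \|\widehat f\|_q^q-\norm{H_f}_q^q\ge q\int_\R H_f^{q-1}\bigl(|\widehat f|-H_f\bigr)\dd\xi .
\]
On $\Omega$ we use Lemma \ref{lem:small}(ii) and $H_f\le\delta$. On its complement we use Lemma \ref{lem:small}(i) and H\"older's inequality. For large $q$ this yields
\[
 \|\widehat f\|_q^q-\norm{H_f}_q^q
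 \ge q\,\delta^2(d\Lambda)^q\Bigl(\frac{\mu(\Omega)}{13}-\frac2\Lambda\,\mu(\R\setminus\Omega)^{1/p}\Bigr)>0 .
\]
By Beckner's inequality \eqref{eq:beckner}, $\norm{H_f}_q<\BB_p\norm f_p$. This contradicts the choice of $f$, so \eqref{eq:main} holds for all sufficiently large $q$. Optimality is \eqref{eq:lower}.
\end{proof}

\subsection{Passage to \texorpdfstring{$L^p$}{Lp}}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
For each integer $N$, the truncation $f_{[-N,N]}$ lies in $L^1\cap L^p$. By \eqref{eq:CK} and Fatou's lemma,
\[
 \norm{H_f}_{p'}\le\liminf_{N\to\infty}\big\|H_{f_{[-N,N]}}\big\|_{p'}\le C_p\norm f_p .
\]
It remains to apply Theorems \ref{thm:main} and \ref{thm:all}.
\end{proof}

\begin{remark}
Conjecture \eqref{eq:conj} remains open when $2<p'<q_0$ and $p'$ is not an even integer. We have not computed an admissible value of $q_0$. The argument of Section \ref{sec:young} uses $p'/2$ tensor factors, and we do not know a substitute for it when $p'/2$ is fractional.
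\end{remark}

\begin{remark}
Near the Plancherel endpoint, Theorem \ref{thm:all} determines the order of $1-C_p$. As $p\uparrow2$,
\[
 \tfrac12\log\tfrac{27}{16}+o(1)\le\frac{1-C_p}{1/p-1/2}\le\log\tfrac\e2+o(1).
\]
The two constants are $0.2616\ldots$ and $0.3068\ldots$, and \eqref{eq:conj} predicts the second.
\end{remark}

\end{document}
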